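\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{lm}{Lemma}[section]
\newtheorem{thm}[lm]{Theorem}
\newtheorem{cor}[lm]{Corollary}
\newtheorem{df}[lm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\Sel}{\mathrm{SEL}}
\newcommand{\Disj}{\mathrm{DISJ}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Zero patterns in three-party communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nondeterministic quantum protocol for a relation accepts with positive
probability exactly the members of this relation. For two players its optimal
cost is governed by the least rank of a matrix with a prescribed zero pattern.
For three players in the number-on-forehead model, matrices of rank one are
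replaced by cylinder products, and the usual lower bound methods no longer
apply. We prove that over every field a function with the zero pattern of
three-party disjointness on $N$ elements needs $2^{\Omega(N)}$ cylinder
products, whatever its nonzero values are. Hence the nondeterministic quantum
complexity of this problem is $\Theta(N)$. Our underlying theorem allows
one-sided errors and more general summands, and it also gives exponential
lower bounds for depth-four circuits and for the stabilizer rank of all states
with a given support.
\end{abstract}

\maketitle

\section{Introduction}

Bounding the rank of a matrix by looking only at the positions of its zeros is
a basic technique of combinatorics. In communication complexity it has an
exact meaning. As de~Wolf showed \cite{dW}, the logarithm of the least rank of
a complex matrix with support $R$ is, up to an additive constant, the number
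of qubits that two players must exchange in order to accept with positive
probability precisely the pairs in $R$. It is natural to ask what happens when
a third player joins.

In the number-on-forehead model of Chandra, Furst and Lipton \cite{CFL} the
input is a triple $(x,y,z)$ and each player sees two of its entries. The role
of matrices of rank one is played by the \emph{cylinder products}
$u(x,z)\,v(y,z)\,h(x,y)$. A protocol without prior entanglement that exchanges
$c$ qubits has an acceptance probability which is a sum of $4^c$ such products
(see \cite{LSS}). This leads to the following two questions.
\begin{itemize}
\item Is there an explicit relation such that every function with this support
needs exponentially many cylinder products?
\item Is there an explicit relation for which nondeterministic quantum
protocols with three players need linearly many qubits?
\end{itemize}
The standard candidate is the disjointness relation $\Disj_N$, which consists
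of all triples of subsets of $\{1,\ldots,N\}$ with empty intersection. Its
deterministic complexity is linear \cite{RY}, and bounded-error quantum
protocols need $\Omega(\sqrt N)$ qubits \cite{Sh}. Nondeterministic quantum
protocols with several players were studied by Villagra, Nakanishi, Yamashita
and Nakashima \cite{VNYN}, but their tensor rank method gives lower bounds
only when each player sees just one entry. To our knowledge, in the
number-on-forehead model not even a superlogarithmic bound was known for a
relation decidable in polynomial time.

The main obstacle is that the discrepancy method \cite{BNS} and its
refinements control the size of the coefficients in a sum of cylinder
products. They do not exclude a short sum with very large coefficients that
cancel. This difficulty is already present for sums of quadratic phases
$(-1)^{q}$, which are special cylinder products, and even when all values of
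the function are prescribed (see \cite{Wi,SL}).

Recently a new tool became available: points of Strassen's asymptotic spectrum
\cite{St} that measure tensors by Euclidean lengths \cite{OAI}. With their
help Liu and Zhou \cite{LZ} proved that tensor powers of magic states have
exponential stabilizer rank, and Labib and Russo \cite{LR}, among others,
extended this to approximations in the Euclidean norm. These results concern
stabilizer states, and they prescribe the amplitudes exactly or approximately.
So they leave both questions above open.

In this paper we answer both questions positively. Over every field, a
function with support $\Disj_N$ needs $2^{N/1024-O(\log N)}$ cylinder
products. We derive this from a bound for a subproblem $\Sel_n$ of
disjointness, which is stronger in two respects. First, the function only has
to vanish outside $\Sel_n$ and be nonzero on a $2^{-o(n)}$ fraction of it.
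Second, each cylinder product may be multiplied by the indicator of an
equation $\alpha(x)+\beta(y)+\gamma(z)=0$ over an arbitrary Abelian group.
Such summands include all stabilizer states and all exact threshold functions.
The relation $\Sel_n$ has randomised protocols of constant cost. Thus we also
extend to quantum protocols, with a linear bound, the explicit separations of
randomised from nondeterministic communication in \cite{KLM,KL}.

The only deep result that we use is the existence theorem of the preprint
\cite{OAI}, quoted below as Theorem~\ref{thm-flat}. From \cite{LZ} we take the
idea of contracting a tensor at one site so that one expensive term dominates
the cheap ones. Keeping many cheap terms under control by Hamming distance is
an idea of Helsen, used in \cite{LR}. The new point is a construction in which
the contracting site retains all the indices, so that the nonzero values of
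the function play no role. Our method is limited to three players and to zero
patterns. It says nothing about sign patterns, that is, about unbounded-error
protocols.

\section{Definitions and notation}

Throughout, $\K$ is an arbitrary field and $X,Y,Z$ are finite sets. The
\emph{support} $\supp F$ of a function $F$ is the set of arguments at which it
is nonzero. We write $[P]$ for the element of $\K$ that is $1$ if the
condition $P$ holds and $0$ otherwise.

\begin{df}
A function $g\colon X\times Y\times Z\to\K$ is \emph{elementary} if
\begin{equation}\label{eq-elementary}
g(x,y,z)=u(x,z)\,v(y,z)\,h(x,y)\,[\alpha(x)+\beta(y)+\gamma(z)=0]
\end{equation}
for some $\K$-valued functions $u,v,h$ and some maps $\alpha,\beta,\gamma$
into an Abelian group. For $F\colon X\times Y\times Z\to\K$ we denote by
$\rk F$ the least number of elementary functions whose sum is $F$.
\end{df}

Different summands may use different groups. Cylinder products are elementary,
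so lower bounds on $\rk F$ apply to sums of cylinder products. Substituting a
function of $x$ for $x$ does not increase $\rk$, and the same holds for $y$
and $z$.

Next we define the hard relation. We view $x\in\Z_2^{2n}$ as a list of $n$
pairs $(x_{l,0},x_{l,1})$. A word $w\in\{0,1\}^n$ selects one bit from each
pair, and we put
\[
x[w]=(x_{1,w_1},\ldots,x_{n,w_n})\in\Z_2^n .
\]
If $\overline w$ is the complementary word, then $x[w]$ and $x[\overline w]$
together list all bits of $x$. For $X=Y=\Z_2^{2n}$ and
$Z=\{0,1\}^n\times\Z_2^n$ let
\[
\Sel_n=\{(x,y,(w,t)) : x[w]+y[w]=t\}.
\]
A member of $\Sel_n$ is determined by $x$, $y$ and $w$, which can be chosen
freely. We write $d(w,w')$ for the Hamming distance.

Let $J$ be a finite set of \emph{sites}. A \emph{tensor} on $J$ is an element
of $\bigotimes_{P\in J}V_P$, where the $V_P$ are finite-dimensional vector
spaces over $\K$. Basis vectors are written as $\ket{a}$. A tensor is a
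\emph{restriction} of $T$ if it is obtained from $T$ by applying a linear map
at each site. The direct sum $T\oplus T'$ and the product $T\otimes T'$ have
the spaces $V_P\oplus V'_P$ and $V_P\otimes V'_P$, respectively, at the site
$P$. A tensor on a subset of $J$ is regarded as a tensor on $J$ with
one-dimensional spaces at the other sites.

For $S\subseteq J$, the \emph{label} of size $q$ on $S$ is the tensor
\[
\langle q\rangle_S=\sum_{a=1}^{q}\ \bigotimes_{P\in S}\ket{a}_P .
\]
One can think of it as a variable with $q$ values that is known to the sites
in $S$.

A \emph{spectral point} on $J$ is a function $\phi$ from tensors on $J$ to the
nonnegative reals that does not increase under restrictions and satisfies
\[
\phi(0)=0,\quad \phi(1)=1,\quad
\phi(T\oplus T')=\phi(T)+\phi(T'),\quad
\phi(T\otimes T')=\phi(T)\phi(T').
\]
Here $1$ is the scalar tensor. If $T$ and $T'$ lie in the same space, then
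$T\pm T'$ is a restriction of $T\oplus T'$. Hence
\begin{equation}\label{eq-subadd}
\phi(T\pm T')\leq\phi(T)+\phi(T').
\end{equation}

We need the planar case of \cite[Theorem~1.1]{OAI}. We use the formulation
that is given, for the complex field, in \cite[Theorem~A]{LZ}.

\begin{thm}[\cite{OAI}]\label{thm-flat}
For a finite noncollinear set $J\subseteq\mathbb R^2$ let $W(J)$ be half the
perimeter of its convex hull. Over every field there are spectral points
$\phi_J$, one on each such set $J$, with the following properties.
\begin{enumerate}
\item For distinct $P,Q\in J$ we have
$\phi_J(\langle 2\rangle_{\{P,Q\}})^{W(J)}=2^{\|P-Q\|}$, where $\|\cdot\|$ is
the Euclidean norm.
\item If $I\subseteq J$ is noncollinear and $T$ is a tensor on $I$, then
$\phi_I(T)^{W(I)}=\phi_J(T)^{W(J)}$.
\end{enumerate}
\end{thm}

\section{The structure of elementary functions}

In this section we attach a tensor to every function $F$ and bound its
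spectral value in terms of $\rk F$. For the rest of the paper we fix the four
sites
\[
A=(-3,0),\qquad B=(0,4),\qquad C=(0,0),\qquad D=(3,0).
\]
The triangle $ABC$ has sides $3,4,5$ and half-perimeter $6$. The convex hull
of all four sites is the triangle $ABD$, with sides $5,5,6$ and half-perimeter
$8$. Let $\psi=\phi_{\{A,B,C\}}$ and $\phi=\phi_{\{A,B,C,D\}}$. By
Theorem~\ref{thm-flat},
\begin{equation}\label{eq-compatible}
\psi(T)^6=\phi(T)^8\qquad\text{for every tensor $T$ on $\{A,B,C\}$.}
\end{equation}

\begin{lm}\label{lm-labels}
For the following sets $S$ and all $q\geq1$ we have
$\phi(\langle q\rangle_S)^8=q^{\kappa(S)}$.
\[
\begin{array}{c|cccccccc}
S & AC & CD & BC & AB & AD & ACD & ABC & ABCD\\ \hline
\kappa(S) & 3 & 3 & 4 & 5 & 6 & 6 & 6 & 8
\end{array}
\]
\end{lm}

\begin{proof}
First let $q=2$. For pairs of sites the statement is part of
Theorem~\ref{thm-flat}. A label of size $2$ on all sites is $1\oplus1$. This
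gives $\phi(\langle2\rangle_{ABCD})=2$ and $\psi(\langle2\rangle_{ABC})=2$,
and the value for $ABC$ follows from \eqref{eq-compatible}. Using linear maps
at $C$ only, we can restrict $\langle2\rangle_{AC}\otimes\langle2\rangle_{CD}$
to $\langle2\rangle_{ACD}$, and the latter to $\langle2\rangle_{AD}$. Since
$3+3=6$, this determines the value for $ACD$.

For general $q$, note that $\langle q\rangle_S^{\otimes k}$ is a label of size
$q^k$, and that a label restricts to every smaller label on the same set. So
$\phi(\langle q\rangle_S)^k$ lies between
$\phi(\langle2\rangle_S)^{\lfloor k\log_2q\rfloor}$ and
$\phi(\langle2\rangle_S)^{\lceil k\log_2q\rceil}$. It remains to take $k$-th
roots and let $k\to\infty$.
\end{proof}

For $F\colon X\times Y\times Z\to\K$ we define
\[
T(F)=\sum_{x,y,z}F(x,y,z)\,\ket{x,z}_A\,\ket{y,z}_B\,\ket{x,y}_C .
\]
If $F$ is constantly $1$, this is the product of the labels $x$ on $AC$, $y$
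on $BC$ and $z$ on $AB$. We denote that tensor by $T_{X,Y,Z}$. By
Lemma~\ref{lm-labels} and \eqref{eq-compatible},
\begin{equation}\label{eq-box}
\psi(T_{X,Y,Z})=|X|^{1/2}\,|Y|^{2/3}\,|Z|^{5/6}.
\end{equation}

\begin{lm}\label{lm-rank}
Every function $F\colon X\times Y\times Z\to\K$ satisfies
\[
\phi(T(F))^8\leq(\rk F)^6\,|X|^3\,|Y|^4\,|Z|^5 .
\]
\end{lm}

\begin{proof}
The map $F\mapsto T(F)$ is linear. So by \eqref{eq-subadd},
\eqref{eq-compatible} and \eqref{eq-box} it is enough to show that
$\psi(T(g))\leq\psi(T_{X,Y,Z})$ for every elementary $g$.

Write $g$ as in \eqref{eq-elementary}. Multiplication by $u$, $v$ and $h$ is
performed by diagonal maps at $A$, $B$ and $C$, respectively. We may therefore
assume that $g=[\alpha(x)+\beta(y)+\gamma(z)=0]$. Let $X_a$, $Y_b$, $Z_c$ be
the nonempty fibres of $\alpha$, $\beta$, $\gamma$. Then $T(g)$ is the sum of
the tensors $T_{X_a,Y_b,Z_c}$ over all triples with $a+b+c=0$. Any two entries
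of such a triple determine the third. Hence different summands use disjoint
sets of basis vectors at each of the three sites, and the sum is direct.

Put $p_a=|X_a|/|X|$, $q_b=|Y_b|/|Y|$ and $s_c=|Z_c|/|Z|$. By \eqref{eq-box}
and the inequality between the weighted geometric and arithmetic means,
\begin{align*}
\frac{\psi(T(g))}{\psi(T_{X,Y,Z})}
&=\sum_{a+b+c=0}(p_aq_b)^{1/6}(p_as_c)^{1/3}(q_bs_c)^{1/2}\\
&\leq\sum_{a+b+c=0}
\Bigl(\frac{p_aq_b}{6}+\frac{p_as_c}{3}+\frac{q_bs_c}{2}\Bigr)\leq1 .
\end{align*}
The last step again uses that each pair of entries occurs in at most one
triple.
\end{proof}

\section{A separation principle}

Now let $F$ be a function that vanishes outside $\Sel_n$. It is determined by
the values
\[
f_w(x,y)=F\bigl(x,y,(w,x[w]+y[w])\bigr).
\]
Let $\rho_w$ be the fraction of pairs $(x,y)$ with $f_w(x,y)\neq0$.

In $T(F)$ the word $w$ is known at $A$ and $B$, but not at $C$. We are going
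to let $C$ guess this word and pass to $D$ those bits of $x$ that the guess
does not select. Every wrong position in a guess lowers the spectral value of
the corresponding term. If the possible words are far apart, the wrong guesses
therefore cannot cancel the correct ones. The tensor then behaves as if $w$
were a label on $ABC$ instead of $AB$, and Lemma~\ref{lm-rank} charges the
difference to $\rk F$. The next lemma makes this precise.

\begin{lm}\label{lm-separation}
Suppose that $\supp F\subseteq\Sel_n$ and $1\leq M\leq2^n$. For any words
$w^{(i)}\in\{0,1\}^n$, indexed by $i\in\Z_M$ and not necessarily distinct, put
$\delta=\frac1M\sum_i\rho_{w^{(i)}}$. Then
\begin{equation}\label{eq-separation}
\frac{\delta}{5n}\,M^{3/4}\ \leq\ (\rk F)^{3/4}M^{5/8}
+\sum_{i\neq j}2^{-d(w^{(i)},w^{(j)})/8}.
\end{equation}
\end{lm}

\begin{proof}
We may assume that $\delta>0$. We abbreviate $f_i=f_{w^{(i)}}$ and
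$t_i=x[w^{(i)}]+y[w^{(i)}]$, so that $t_i$ depends on $x$ and $y$. For
$i,j\in\Z_M$ let
\[
R_{ij}=\sum_{x,y}f_i(x,y)\,
\ket{x,i,t_i}_A\,\ket{y,i,t_i}_B\,\ket{x,y,j}_C\,
\ket{x[\overline w^{(j)}]}_D .
\]
All these tensors lie in the same space. Put
\[
R=\sum_{i,j}R_{ij},\qquad \Delta=\sum_iR_{ii},\qquad \Lambda=2^{22n/8}.
\]
Since $\Delta=R-\sum_{i\neq j}R_{ij}$, inequality \eqref{eq-subadd} gives
\[
\phi(\Delta)\leq\phi(R)+\sum_{i\neq j}\phi(R_{ij}).
\]
So \eqref{eq-separation} follows from the next three claims after division by
$\Lambda$.

\begin{claim}
$\phi(R)\leq(\rk F)^{3/4}M^{5/8}\Lambda$.
\end{claim}

Define $F'(x,y,(i,t))=F(x,y,(w^{(i)},t))$ for $(i,t)\in\Z_M\times\Z_2^n$. Then
$\rk F'\leq\rk F$. Because $F$ vanishes outside $\Sel_n$, we have
\[
T(F')=\sum_{i}\sum_{x,y}f_i(x,y)\,
\ket{x,i,t_i}_A\,\ket{y,i,t_i}_B\,\ket{x,y}_C .
\]
Multiply this tensor by the label $\sum_{s\in\Z_2^n}\ket{s}_C\ket{s}_D$, and
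apply at $C$ the linear map
\[
\ket{x,y}\otimes\ket{s}\ \longmapsto
\sum_{j\,:\,x[\overline w^{(j)}]=s}\ket{x,y,j}.
\]
The result is $R$. By Lemmas~\ref{lm-rank} and~\ref{lm-labels},
\[
\phi(R)^8\leq(\rk F)^6\,(2^{2n})^3\,(2^{2n})^4\,(M2^n)^5\cdot(2^n)^3
=(\rk F)^6M^52^{22n},
\]
as claimed.

\begin{claim}
$\phi(R_{ij})\leq2^{-d(w^{(i)},w^{(j)})/8}\Lambda$ for all $i,j$.
\end{claim}

Fix $i$ and $j$. We take one label of size $2$ for each bit of $x$ and each
bit of $y$. The bits of $y[w^{(i)}]$ are placed on $ABC$, and the other bits
of $y$ on $BC$. The $l$-th pair of $x$ is placed as follows.
\begin{itemize}
\item If $w^{(i)}_l=w^{(j)}_l$, the bit selected by $w^{(i)}$ is placed on
$ABC$ and the other bit on $ACD$. Their values of $\kappa$ add up to $6+6=12$.
\item If $w^{(i)}_l\neq w^{(j)}_l$, the bit selected by $w^{(i)}$ is placed on
$ABCD$ and the other bit on $AC$. Their values of $\kappa$ add up to $8+3=11$.
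\end{itemize}
The sum of $\kappa$ over all these labels is
$6n+4n+12n-d(w^{(i)},w^{(j)})$. So their product has the value
$2^{-d(w^{(i)},w^{(j)})/8}\Lambda$.

In this product $A$ knows $x$ and $y[w^{(i)}]$, while $B$ knows $y$ and
$x[w^{(i)}]$. Thus both can compute $t_i$. The site $D$ knows exactly
$x[\overline w^{(j)}]$. Finally $C$ knows $x$ and $y$, and so it can multiply
by the scalar $f_i(x,y)$. Hence $R_{ij}$ is a restriction of the product,
which proves the claim.

\begin{claim}
$\phi(\Delta)\geq\frac{\delta}{5n}M^{3/4}\Lambda$.
\end{claim}

We index the terms of $\Delta$ by the group $G=\Z_M\times(\Z_2^n)^4$. The
triple $(x,y,i)$ corresponds to $g=(i,a,b,a',b')$, where
\[
a=x[w^{(i)}],\qquad b=y[w^{(i)}],\qquad
a'=x[\overline w^{(i)}],\qquad b'=y[\overline w^{(i)}].
\]
This is a bijection, and we use it to rename the basis at $C$. At $A$ we
rename $(x,i,t)$ as $(i,a,t-a,a')$, and at $B$ we rename $(y,i,t)$ as
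$(i,t-b,b,b')$. Both maps are bijections that use only the index at the
respective site. They turn $\Delta$ into
\[
\Delta(e)=\sum_{g\in G}e(g)\,
\ket{i,a,b,a'}_A\,\ket{i,a,b,b'}_B\,\ket{g}_C\,\ket{a'}_D ,
\]
where $e(g)=f_i(x,y)$. The support $E$ of $e$ has density $\delta$ in $G$.

For the constant function $1$ in place of $e$, the tensor $\Delta(1)$ is the
product of the labels $(i,a,b)$ on $ABC$, $a'$ on $ACD$ and $b'$ on $BC$.
Therefore
\[
\phi(\Delta(1))^8=(M2^{2n})^6\,(2^n)^6\,(2^n)^4=M^62^{22n},
\]
that is, $\phi(\Delta(1))=M^{3/4}\Lambda$.

Let $k=\lfloor\delta^{-1}\ln|G|\rfloor+1$. Since $|G|\leq2^{5n}$, we have
$k\leq(1+5n\ln2)/\delta\leq5n/\delta$. The expected number of elements missed
by $k$ independent random translates of $E$ is $|G|(1-\delta)^k<1$. So there
are $g_1,\ldots,g_k\in G$ and a partition of $G$ into sets
$E_\nu\subseteq E+g_\nu$, for $\nu=1,\ldots,k$.

The index at each site is a homomorphic image of $g$. Hence translating $e$ by
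$g_\nu$ changes $\Delta(e)$ only by a permutation of the basis at each site.
After this translation we apply at $C$ the diagonal map that multiplies
$\ket{g}$ by $e(g-g_\nu)^{-1}$ for $g\in E_\nu$ and by $0$ otherwise. This
shows that $\Delta(1_{E_\nu})$ is a restriction of $\Delta(e)$, where
$1_{E_\nu}$ is the indicator function of $E_\nu$. As
$\Delta(1)=\sum_\nu\Delta(1_{E_\nu})$, inequality \eqref{eq-subadd} yields
$M^{3/4}\Lambda\leq k\,\phi(\Delta)$. The third claim follows, and with it the
lemma.
\end{proof}

\section{Zero patterns}

It remains to choose the words in Lemma~\ref{lm-separation}. They should be
far apart, and they should retain the density of $\supp F$. Independent random
words do both.

\begin{thm}\label{thm-main}
Let $F$ be a function with values in an arbitrary field such that
$\supp F\subseteq\Sel_n$, and let $\rho=|\supp F|/|\Sel_n|$. Then
\[
\rk F\ \geq\ \Bigl(\frac{\rho}{20n}\Bigr)^{3/2}\,2^{n/128}.
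\]
\end{thm}

\begin{proof}
We may assume that $\rho>0$, so that $r=\rk F\geq1$. Put
\[
\theta=\frac{1+2^{-1/8}}{2},\qquad
\lambda=\frac{\rho}{10n},\qquad
m=(\lambda\theta^{-n})^{4/5}.
\]
From $0.918^8>1/2>0.96^{17}$ we get $\theta<0.96<2^{-1/17}$. If $m<1$, then
$\lambda<2^{-n/17}$ and the asserted bound is less than $1$. So assume that
$m\geq1$ and let $M=\lfloor m\rfloor$. Then $m/2\leq M\leq m\leq2^n$.

Choose the $M$ words $w^{(i)}$ independently and uniformly. The expectation of
$\delta$ is $\rho$. For $i\neq j$ the words $w^{(i)}$ and $w^{(j)}$ differ in
each position independently with probability $1/2$, so the expectation of
$2^{-d(w^{(i)},w^{(j)})/8}$ is $\theta^n$. Taking expectations in
\eqref{eq-separation} we obtain
\[
2\lambda M^{3/4}\leq r^{3/4}M^{5/8}+M^2\theta^n .
\]
Since $M\leq m$, the last term is at most $\lambda M^{3/4}$. Hence
$r^{3/4}\geq\lambda M^{1/8}$, and so
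\[
r\geq\lambda^{4/3}(m/2)^{1/6}
=2^{-1/6}\lambda^{22/15}\theta^{-2n/15}
\geq(\lambda/2)^{3/2}\,2^{2n/255}.
\]
As $2/255>1/128$, the theorem follows.
\end{proof}

We now transfer the bound to disjointness. Because the theorem allows small
$\rho$, we can even let several functions share the task of covering the
relation.

\begin{cor}\label{cor-disj}
Let $N\geq8$ and $n=\lfloor N/8\rfloor$. Let $F_1,\ldots,F_s$ be functions,
possibly over different fields, with
$\supp F_1\cup\dots\cup\supp F_s=\Disj_N$. Then
\[
\max_j\,\rk F_j\geq(20ns)^{-3/2}\,2^{n/128}.
\]
In particular, every function with support $\Disj_N$ needs
$2^{N/1024-O(\log N)}$ cylinder products.
\end{cor}

\begin{proof}
Identify $8n$ elements of the universe with the quadruples $(l,e,a,b)$, where
$1\leq l\leq n$, $e\in\{0,1\}$ and $a,b\in\Z_2$. To $x$, $y$ and $(w,t)$ we
assign, respectively, the sets
\begin{gather*}
\{(l,e,a,b):x_{l,e}=a\},\qquad \{(l,e,a,b):y_{l,e}=b\},\\
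\{(l,e,a,b):w_l=e\text{ and }t_l\neq a+b\}.
\end{gather*}
They have a common element if and only if $x[w]+y[w]\neq t$. After this
substitution, which does not increase $\rk$, the union of the supports of the
$F_j$ is $\Sel_n$. One of the supports contains at least a $1/s$ fraction of
$\Sel_n$, and Theorem~\ref{thm-main} applies.
\end{proof}

In a \emph{quantum protocol} the three players start with unentangled
registers. In an order fixed in advance, they apply unitary maps that depend
on the entries they see, and hand qubits to one another. At the end one player
measures a qubit to decide whether to accept. The cost is the number of qubits
handed over. The protocol is a \emph{nondeterministic} protocol for a relation
if this relation is the support of its acceptance probability.

\begin{cor}\label{cor-quantum}
The least cost of a nondeterministic quantum protocol is $\Theta(N)$ for
$\Disj_N$ and $\Theta(n)$ for $\Sel_n$.
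\end{cor}

\begin{proof}
For the upper bounds, one player is sent the entry that this player does not
see. For the lower bounds we recall the standard decomposition of a protocol
\cite{LSS}. Whenever a qubit is handed over, expand it in the computational
basis. This at most doubles the number of product terms in the joint state.
Thus a protocol of cost $c$ ends in a state
\[
\sum_{k=1}^{2^c}\xi_k(x,z)\otimes\eta_k(y,z)\otimes\zeta_k(x,y).
\]
If, say, the first player accepts according to the projection $\Pi$, then the
acceptance probability equals
\[
\sum_{k,k'}\langle\xi_k,\Pi\xi_{k'}\rangle\,
\langle\eta_k,\eta_{k'}\rangle\,\langle\zeta_k,\zeta_{k'}\rangle .
\]
This is a sum of $4^c$ complex cylinder products. Now use
Corollary~\ref{cor-disj} with $s=1$ and Theorem~\ref{thm-main} with $\rho=1$.
\end{proof}

The complement of $\Disj_N$ has a nondeterministic protocol of cost
$O(\log N)$, in which the players test one random element. So for three
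players the class of relations with nondeterministic quantum protocols of
polylogarithmic cost is not closed under complementation. Moreover, one player
knows $x[w]+t$ and another knows $y[w]$. With public random bits they can
compare these vectors by exchanging $O(1)$ random parities. Hence $\Sel_n$ has
constant bounded-error randomised complexity and linear nondeterministic
quantum complexity.

For the next consequence, call a gate an \emph{equation gate} if it tests
whether its Boolean inputs satisfy a linear equation
$c_1g_1+\dots+c_kg_k=c_0$ over some field. The field and the coefficients may
vary from gate to gate. Exact threshold gates with arbitrary real weights are
examples, and so are gates testing a congruence modulo a prime of any size.

\begin{cor}\label{cor-circuits}
Consider circuits of depth four whose layers, starting from the output,
consist of an AND gate, equation gates, arbitrary symmetric gates, and
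conjunctions of at most two literals. Every such circuit computing
$\bigvee_{l=1}^N(x_l\wedge y_l\wedge z_l)$ has $2^{\Omega(N)}$ wires.
\end{cor}

\begin{proof}
Let $s$ be the number of wires. As in H{\aa}stad and Goldmann \cite{HG}, the
inputs of a symmetric gate can be split into three groups that depend only on
$(x,z)$, on $(y,z)$ and on $(x,y)$. The value of the gate is determined by the
number of true inputs in each group. So over every field the gate is a sum of
at most $(s+1)^3$ cylinder products.

To an equation gate we attach the function $c_1g_1+\dots+c_kg_k-c_0$, which is
then a sum of at most $(s+1)^4$ cylinder products. There are at most $s$ such
functions. The circuit rejects exactly when one of them is nonzero, so the
union of their supports is $\Disj_N$. Corollary~\ref{cor-disj} gives
$(s+1)^4\geq(20ns)^{-3/2}2^{n/128}$ with $n=\lfloor N/8\rfloor$, and the bound
follows.
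\end{proof}

Finally, we regard $\Sel_n$ as a set of computational basis states of $6n$
qubits. The \emph{stabilizer rank} of a state is the least number of
stabilizer states of which it is a linear combination.

\begin{cor}\label{cor-stabilizer}
If the support of a state on $6n$ qubits is a subset of $\Sel_n$ of relative
density $\rho$, then its stabilizer rank is at least
$(\rho/(20n))^{3/2}\,2^{n/128}$, whatever its nonzero amplitudes are.
\end{cor}

\begin{proof}
By \cite{DD}, the amplitudes of a stabilizer state are, up to a common factor,
$(\sqrt{-1})^{Q}$ on an affine subspace of $\Z_2^{6n}$ and $0$ elsewhere,
where $Q$ is an integer polynomial of degree at most two in the bits. Each
monomial of $Q$ involves at most two of the blocks $x,y,z$, so the phase is a
cylinder product. The affine subspace is given by an equation
$\alpha(x)+\beta(y)+\gamma(z)=0$ with affine maps into a power of $\Z_2$. Thus
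every stabilizer state is an elementary function, and Theorem~\ref{thm-main}
applies.
\end{proof}

\end{document}
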